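\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Growth of eigenfunctions in negative curvature]{Growth and vanishing of eigenfunctions in negative curvature without equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that \emph{every} eigenfunction of eigenvalue $\lambda$ on a compact hyperbolic surface has order of vanishing $O(\sqrt{\lambda/\log\lambda})$. The same bound holds for its doubling index on balls of radius at most $(\log\lambda)^{-1/2}$. The bounds available before were $o(\sqrt\lambda)$ for all eigenfunctions, and a gain of $(\log\lambda)^{-1/4+\epsilon}$ along a full density subsequence. On negatively curved manifolds of any dimension $n$, we raise the exponent in Hezari's logarithmic improvements for full density subsequences from $\frac1{2n}$ to $\frac1{n-1}$. For the order of vanishing, a larger exponent would improve B\'erard's multiplicity bound for almost all eigenvalues.
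\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, and let $\psi_\lambda$ be a real, $L^2$ normalized eigenfunction of the positive Laplacian, $\Delta_g\psi_\lambda=\lambda\psi_\lambda$. We write $Z_{\psi_\lambda}$ for its nodal set, $\nu_x(\psi_\lambda)$ for its order of vanishing at $x$, and
$$N(B_\delta(x))=\log\frac{\sup_{B_{2\delta}(x)}|\psi_\lambda|^2}{\sup_{B_\delta(x)}|\psi_\lambda|^2}$$
for its doubling index. By Donnelly--Fefferman \cite{DF}, the last two quantities are $O(\sqrt\lambda)$, which is sharp on the sphere. Hezari \cite{He} showed that one gains a factor $r$ when $\int_{B_r(x)}|\psi_\lambda|^2\asymp r^n$ for all $x$. In negative curvature, small scale quantum ergodicity \cite{Han,HeRi} then gives
\begin{equation}\label{old}
\nu_x(\psi_{\lambda_j})\le C(\log\lambda_j)^{-\frac1{2n}+\epsilon}\sqrt{\lambda_j},\qquad
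\mathcal H^{n-1}(Z_{\psi_{\lambda_j}})\le C(\log\lambda_j)^{-\frac{2\alpha-1}{2n}+\epsilon}\lambda_j^\alpha
\end{equation}
along a full density subsequence of any eigenbasis. Here and below $\alpha=\alpha(n)>\frac12$ is the exponent of Logunov \cite{La}.

In this article we replace equidistribution by much weaker lower bounds, which can be proved on smaller balls. On hyperbolic surfaces this doubles the exponent in the first estimate of \eqref{old} and removes the exceptional eigenfunctions altogether.

\begin{theo}\label{main}
Let $(X,g)$ be a closed surface of constant curvature $-1$. There are constants $C_0,C,\lambda_0\geq1$, depending only on $(X,g)$, such that for every eigenfunction $\psi_\lambda$ with $\lambda\ge\lambda_0$ and every $x\in X$,
\begin{equation}\label{mass}
\sup_{B_r(x)}|\psi_\lambda|\ge\lambda^{-\exp(C_0/r^2)}\qquad\text{for }\ \Big(\frac{10\,C_0}{\log\lambda}\Big)^{1/2}\le r\le1 .
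\end{equation}
Consequently
\begin{equation}\label{mainN}
N(B_\delta(x))\le C\sqrt{\frac{\lambda}{\log\lambda}}\qquad\text{for }\ 0<\delta\le(\log\lambda)^{-1/2},
\end{equation}
\begin{equation}\label{mainOV}
\nu_x(\psi_\lambda)\le C\sqrt{\frac{\lambda}{\log\lambda}} .
\end{equation}
\end{theo}

Our second result improves both estimates of \eqref{old} in their original generality.

\begin{theo}\label{NC}
Let $(X,g)$ have dimension $n\ge2$ and negative sectional curvatures, and let $A>0$. There is $C=C(X,g,A)$ with the following property. For any orthonormal basis $\{\psi_{\lambda_j}\}$ of real eigenfunctions there is $S\subset\mathbb N$ with
\begin{equation}\label{exc}
\operatorname{card}\{j\notin S:\lambda_j\le\Lambda\}\le C\Lambda^{n/2}(\log\Lambda)^{-A}\qquad(\Lambda\ge2),
\end{equation}
such that for all $j\in S$ and $x\in X$,
\begin{equation}\label{NCmass}
\int_{B_{r_j}(x)}|\psi_{\lambda_j}|^2\ge(\log\lambda_j)^{-3},\qquad\text{where }\ r_j=C\Big(\frac{(\log\log\lambda_j)^2}{\log\lambda_j}\Big)^{\frac1{n-1}}.
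\end{equation}
Moreover, for $j\in S$, $x\in X$ and $0<\delta\le r_j$,
\begin{equation}\label{NCbounds}
N(B_\delta(x))+\nu_x(\psi_{\lambda_j})\le C'r_j\sqrt{\lambda_j},\qquad
\mathcal H^{n-1}(Z_{\psi_{\lambda_j}})\le C'r_j^{2\alpha-1}\lambda_j^\alpha,
\end{equation}
with $C'=C'(X,g)$.
\end{theo}

By Weyl's law $S$ has full density. Thus \eqref{old} holds with $n-1$ in place of $2n$.

\subsection{Main idea}
The argument of \cite{He} only needs $\psi_\lambda$ to be no smaller than $e^{-Kr\sqrt\lambda}\sup_X|\psi_\lambda|$ somewhere in each ball of radius $r$ (Lemma \ref{doubling}). So the task is to exclude balls on which $\psi_\lambda$ is extremely small.

On a hyperbolic surface, write $\lambda=\frac14+s^2$. The eigenfunction is the Poisson transform of a distribution $\cL$ on the circle. If $\psi_\lambda$ is very small on $B_r(x)$, the Fourier coefficients $c_m$ of $\cL$ almost vanish for $|m|\lesssim rs$. This spectral gap is repeated at every lift of $x$. We deduce that the holomorphic function $F(w)=\sum_{m\ge0}c_me^{-m/s}w^m$ is very small on boundary arcs of relative size $r$, at all locations and over a long range of scales. By subharmonicity of $\log|F|$, about $r^{-2}$ scales suffice to double the gap. About $\log s$ scales are available, so for $r\gg(\log s)^{-1/2}$ we can keep doubling until $\psi_\lambda$ is small everywhere, which is absurd.

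Playing a spectral gap against the logarithmic integral is the mechanism of Beurling's gap theorem (see \cite[Ch.~VII]{Ko}). That a hole in $X$ produces holes at all scales on the boundary is the starting point of Dyatlov--Jin \cite{DJ}; see also the sketch in \cite{Co}. We do not use the fractal uncertainty principle.

For Theorem \ref{NC}, we show that an eigenfunction with little mass in a ball must live on geodesics that miss the ball for a logarithmic time. A trace estimate then bounds the number of such eigenfunctions by the measure of these geodesics. Counting exceptional eigenfunctions by a classical large deviation bound is an idea found in Anantharaman--Rivi\`ere \cite{AR}. Here the bound must have the right dependence on $r$.

\subsection{Background on doubling estimates and nodal sets}
Logunov and Malinnikova \cite{LM} expressed the belief that the doubling bound of \cite{DF} can be improved in negative curvature. On negatively curved surfaces, Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN} proved that all eigenfunctions have mass bounded below on each fixed open set. With Lemma \ref{doubling} this gives $\nu_x(\psi_\lambda)=o(\sqrt\lambda)$. We know of no earlier rate valid for all eigenfunctions. Those proofs rest on the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}, whose effective form \cite{JZ} has an exponent that is at least doubly exponentially small in the parameters of the fractal set.

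As for nodal sets, the recent preprint \cite{O1} gives the sharp bound $C\sqrt\lambda$ on all smooth surfaces, and \cite{O2} gives smooth counterexamples to this bound in dimensions three and four. The nodal estimate in \eqref{NCbounds} is therefore of interest only for $n\ge3$.

\subsection{Background on small scale quantum ergodicity}
On negatively curved manifolds, mass is known to be comparable to volume on balls of radius $(\log\lambda)^{-\kappa}$, $\kappa<\frac1{2n}$, along a full density subsequence \cite{Han,HeRi}. For quantum cat maps, the model for $n=2$, Han \cite{Han2} reaches every $\kappa<1$ in position space and shows that this range is sharp. The radius in \eqref{NCmass} has the corresponding exponent, but we prove only a lower bound there, not equidistribution.

\subsection{Some remarks}

\begin{rema}
The exponent $\frac1{n-1}$ is tied to multiplicities. The lowest Taylor term of an eigenfunction is a harmonic polynomial, so vanishing to order $k$ at $x$ imposes at most $Ck^{n-1}$ conditions on an eigenspace. An eigenspace of large dimension $M$ thus has an orthonormal basis half of whose elements vanish at $x$ to order at least $cM^{1/(n-1)}$. A larger exponent in our bound for $\nu_x$ would therefore improve B\'erard's bound $M\le C\lambda^{\frac{n-1}2}/\log\lambda$ \cite{Be} by a power of $\log\lambda$, for a full density set of indices.
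\end{rema}

\begin{rema}
For fixed $r$, \eqref{mass} is weaker than the result of \cite{DJ}. Its use lies in the dependence on $r$. We do not know whether \eqref{mainOV} holds with $\sqrt\lambda/\log\lambda$, or whether Theorem \ref{main} extends to variable curvature or to higher dimensions.
\end{rema}

Throughout, $C,c>0$ depend only on $(X,g)$ unless otherwise stated, and may change from line to line. Numbered constants stay fixed.

\section{Proofs of the growth, vanishing and nodal estimates}

The following lemma reduces everything to \eqref{mass} and \eqref{NCmass}. It is the argument of \cite{He} under a weaker hypothesis.

\begin{lem}\label{doubling}
There is $r_0(g)>0$ such that the following holds. Suppose that $\lambda^{-1/2}\le r\le r_0(g)$ and
\begin{equation}\label{weak}
\sup_{B_r(x)}|\psi_\lambda|\ge e^{-Kr\sqrt\lambda}\sup_X|\psi_\lambda|\qquad\text{for all }x\in X.
\end{equation}
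Then for all $x\in X$ and $0<\delta\le10r$,
$$N(B_\delta(x))+\nu_x(\psi_\lambda)\le Cr\sqrt\lambda,\qquad \mathcal H^{n-1}(Z_{\psi_\lambda})\le Cr^{2\alpha-1}\lambda^\alpha,$$
where $C$ depends only on $(X,g)$ and $K$.
\end{lem}

We use two known facts. For a harmonic function $H\not\equiv0$ on $X\times\R$, put $\cN(p,\delta)=\log\big(\sup_{B_{2\delta}(p)}|H|/\sup_{B_\delta(p)}|H|\big)$.

\begin{theo}[{\cite{GL}, \cite[Lemma 1.3 and Theorem 6.1]{La}}]\label{known}
There is $\rho_0(g)>0$ such that for $\rho\le\rho_0$:
\begin{enumerate}
\item $\cN(p,\delta)\le C(\cN(p,\rho)+1)$ for all $p$ and $0<\delta\le\rho/4$.
\item If $M\ge1$ and $\cN(p,\delta)\le M$ for all $p$ and all $\delta\le\rho$, then for all $p$,
$$\mathcal H^n(\{H=0\}\cap B_{c\rho}(p))\le C\rho^nM^{2\alpha}.$$
\end{enumerate}
\end{theo}

The constants are uniform in $p$ because $X$ is compact and the metric is invariant under translations of $\R$.

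\begin{proof}[Proof of Lemma \ref{doubling}]
Let $H(x,t)=\psi_\lambda(x)e^{t\sqrt\lambda}$ and $r_0=\rho_0/40$. By \eqref{weak}, $\cN(p,40r)\le(K+80)r\sqrt\lambda$ for all $p$. By (1), $\cN(p,\delta)\le Cr\sqrt\lambda$ for $\delta\le10r$. Taking $p=(x,0)$ gives
$$\sup_{B_{2\delta}(x)}|\psi_\lambda|\le\sup_{B_{2\delta}(p)}|H|\le e^{Cr\sqrt\lambda}\sup_{B_\delta(p)}|H|\le e^{(C+10)r\sqrt\lambda}\sup_{B_\delta(x)}|\psi_\lambda|,$$
which is the doubling bound. Iterating it, $\sup_{B_{2^{-k}r}(x)}|\psi_\lambda|\ge e^{-Ckr\sqrt\lambda}\sup_{B_r(x)}|\psi_\lambda|$. The left side is $O(2^{-k\nu_x(\psi_\lambda)})$ as $k\to\infty$, so $\nu_x(\psi_\lambda)\le Cr\sqrt\lambda$.

Finally, cover $X\times[0,r]$ by $Cr^{-n}$ balls of radius $cr$. Since $\{H=0\}=Z_{\psi_\lambda}\times\R$, (2) gives $r\,\mathcal H^{n-1}(Z_{\psi_\lambda})\le C(r\sqrt\lambda)^{2\alpha}$.
\end{proof}

\subsection{Proof of \eqref{mainN}, \eqref{mainOV} and \eqref{NCbounds}}
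By Sobolev embedding, $\sup_X|\psi_\lambda|\le C\lambda^n$. In Theorem \ref{main} take $r=(10C_0/\log\lambda)^{1/2}$, so that the right side of \eqref{mass} is $\exp(-\lambda^{1/10}\log\lambda)$. In Theorem \ref{NC} take $r=r_j$ and use \eqref{NCmass}. In both cases $r\sqrt\lambda\ge\lambda^{1/3}$ for large $\lambda$. Hence \eqref{weak} holds with $K=1$, and Lemma \ref{doubling} applies. In Theorem \ref{NC}, the boundedly many indices for which $\lambda_j$ is not large enough are removed from $S$. \qed

\section{Proof of the lower bound on hyperbolic surfaces}

We now prove \eqref{mass}. Passing to a double cover, we may assume that $X$ is orientable. Write $X=\Gamma\backslash\mathbb D$, where $\mathbb D$ is the Poincar\'e disc, $\Gamma\subset G=PSU(1,1)$, and $0$ is a lift of $x$. Every point of $\mathbb D$ is within distance $D_0=\operatorname{diam}X$ of the orbit $\Gamma0$. Put $\lambda=\frac14+s^2$ and $\sigma=\frac12+is$. We always assume that $s$ is large in terms of $X$ alone.

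\subsection{The boundary distribution}
Let $P(z,\zeta)=(1-|z|^2)/|\zeta-z|^2$. The principal series representation
$$\pi(g)f(\zeta)=P(g0,\zeta)^\sigma f(g^{-1}\zeta)$$
of $G$ is unitary on $L^2(S^1,d\theta/2\pi)$. We use the following standard fact \cite{GGP,BR}. There is an isometry $\iota:L^2(S^1)\to L^2(\Gamma\backslash G)$ that intertwines $\pi$ with right translation, maps smooth functions continuously to smooth functions, and satisfies $(\iota1)(\Gamma g)=\psi_\lambda(g0)$.

Define $\cL(f)=(\iota f)(\Gamma)$, $e_m=e^{im\theta}$ and $c_m=\cL(e_m)$. Since $\cL(\pi(g)f)=(\iota f)(\Gamma g)$, we have
\begin{equation}\label{inv}
\cL(\pi(\gamma)f)=\cL(f)\quad(\gamma\in\Gamma),\qquad \psi_\lambda(z)=\cL\big(P(z,\cdot)^\sigma\big).
\end{equation}
The Lie algebra acts by operators $a(\theta)\partial_\theta+\sigma a'(\theta)$, where $a$ is a trigonometric polynomial of degree at most one. The embedding $H^2\subset C^0$ on the compact three-manifold $\Gamma\backslash G$ therefore gives
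\begin{equation}\label{growth}
|c_m|\le C(s+|m|)^2 .
\end{equation}
Changing $x$ conjugates $\Gamma$, which only moves the point of evaluation in $\Gamma\backslash G$. So $C$ is independent of $x$.

\begin{lem}\label{radial}
If $2/s\le r\le1$ and $|m|\le rs/4$, then $|c_m|\le Cs^{1/2}\sup_{B_r(x)}|\psi_\lambda|$.
\end{lem}

\begin{proof}
Write $P(\rho,e^{i\theta})^\sigma=\sum_m\Phi_m(\rho)e^{im\theta}$, where $\Phi_{-m}=\Phi_m$. By \eqref{inv}, $\psi_\lambda(\rho e^{i\theta})=\sum_m c_m\Phi_m(\rho)e^{-im\theta}$. Thus $|c_m\Phi_m(\tanh\frac t2)|\le\sup_{B_r(x)}|\psi_\lambda|$ for $t\le r$. It suffices to show, for $0\le m\le rs/4$, that $v(t)=\sqrt{\sinh t}\,\Phi_m(\tanh\frac t2)$ satisfies $\sup_{[r/2,r]}|v|\ge cs^{-1/2}$.

Expanding $(1-\rho e^{i\theta})^{-\sigma}(1-\rho e^{-i\theta})^{-\sigma}$ gives
$$\Phi_m(\rho)=\frac{\Gamma(\sigma+m)}{\Gamma(\sigma)\,m!}\,\rho^m(1-\rho^2)^\sigma\,{}_2F_1(\sigma,\sigma+m;m+1;\rho^2).$$
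By Gauss's connection formula at $\rho=1$, we have $v(t)=a_+e^{ist}+a_-e^{-ist}+o(1)$ as $t\to\infty$, with
$$|a_+|^2=2\,\frac{|\Gamma(2is)|^2}{|\Gamma(\sigma)|^4}=\frac{\coth\pi s}{2\pi s}.$$
Hence $\limsup_{t\to\infty}|v|^2\ge1/(2\pi s)$.

The eigenvalue equation in polar coordinates reads $v''+Qv=0$, with $Q=s^2-(m^2-\frac14)/\sinh^2t$. On $[r/2,\infty)$, $Q$ is monotone and takes values in $[\frac34s^2,\frac54s^2]$. The energy $E=|v|^2+|v'|^2/Q$ satisfies $|E'|\le|Q'/Q|E$, so it varies there by a factor of at most $\frac53$. Therefore $E\ge c/s$ on $[r/2,r]$. This interval has length at least $1/s$, so on it
$$\sup|v'|\le C\big(s\sup|v|+s^{-1}\sup|v''|\big)\le Cs\sup|v|.$$
Thus $c/s\le E\le C\sup_{[r/2,r]}|v|^2$.
\end{proof}

\subsection{From a spectral gap to smallness on arcs}
We say that $\mathrm{Gap}(r,K)$ holds if
$$|c_m|\le e^{-K}\qquad\text{for all }|m|\le rs.$$
Define
$$F(w)=\sum_{m\ge0}c_me^{-m/s}w^m .$$
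By \eqref{growth}, $F$ is holomorphic near the closed unit disc, and $|F|\le Cs^3$ on that disc.

\begin{lem}\label{arcs}
Assume $\mathrm{Gap}(r,K)$, with $1/\log s\le r\le1$ and $K\le s^{1/4}$. Let $\gamma\in\Gamma$ satisfy $\gamma0=(1-\ell)e^{i\theta_\gamma}$ with $1/s\le\ell\le K/s$. Then
$$|F(e^{-i\theta_*})|\le s^Ce^{-cr^2s\ell}\qquad\text{whenever }|\theta_*-\theta_\gamma|\le r\ell/100 .$$
\end{lem}

\begin{proof}
We measure angles from $\theta_\gamma$, so that $\theta_\gamma=0$. Put
$$\delta=r\ell/100,\qquad p=\lceil12/\delta\rceil,\qquad q=\lfloor rs/p\rfloor .$$
Then $r^2s\ell/1300-1\le q\le K$, so it suffices to prove the bound $s^Ce^{-q/2}$. This is trivial if $q=0$. We may thus assume $q\ge1$, which implies $s\delta\ge12$.

\emph{Step 1: localizing the Cauchy kernel.} With $\omega(\theta)=e^{-1/s+i(\theta-\theta_*)}$ we have $F(e^{-i\theta_*})=\cL\big(1/(1-\omega)\big)$. Set
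$$U(\omega)=\Big(\frac{1+\omega+\dots+\omega^{p-1}}p\Big)^q,\qquad f=\frac{U(\omega)}{1-\omega}.$$
The polynomial $U$ has degree at most $rs$, and its coefficients are nonnegative with sum $1$. So $(1-U)/(1-\omega)$ is a polynomial in $\omega$ of degree less than $rs$ with coefficients in $[0,1]$. By the gap assumption,
\begin{equation}\label{step1}
|F(e^{-i\theta_*})-\cL(f)|\le se^{-K}.
\end{equation}

In the strip $|\Im\theta|\le1/(2s)$ we have $|\omega|\le e^{-1/(2s)}$, so $f$ is holomorphic there and $|f|\le4s$. If also $2\delta\le|\Re\theta|\le\pi$, then $|1-\omega|\ge\delta/2$, and so $|U(\omega)|\le(4/(p\delta))^q\le e^{-q}$. Thus
\begin{equation}\label{fsmall}
|f(\theta)|\le4se^{-q}\qquad\text{for }\ 2\delta\le|\Re\theta|\le\pi,\quad|\Im\theta|\le1/(2s).
\end{equation}

\emph{Step 2: moving to the point $\gamma0$.} By \eqref{inv}, $\cL(f)=\sum_mc_mf_m$, where the $f_m$ are the Fourier coefficients of $\pi(\gamma^{-1})f$. By unitarity $|f_m|\le4s$, so
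\begin{equation}\label{low}
\sum_{|m|\le rs}|c_mf_m|\le Cs^2e^{-K}.
\end{equation}
For the other modes, write $\gamma^{-1}e^{i\theta}=e^{i\beta(\theta)}$. Then
$$\beta'(\theta)=P(\theta):=P(\gamma0,e^{i\theta})=\frac{\ell(2-\ell)}{\ell^2+4(1-\ell)\sin^2(\theta/2)},$$
and
$$f_m=\langle f,\pi(\gamma)e_m\rangle=\frac1{2\pi}\int_{-\pi}^{\pi}f\,P^{1/2}e^{-i\phi_m}\,d\theta,\qquad\phi_m=s\log P+m\beta .$$
In the complex disc $|\theta|\le3\delta$, the denominator of $P$ differs from $\ell^2$ by at most $\ell^2/100$. Hence $\phi_m$ is holomorphic there, and
$$\Re P\ge\frac1\ell,\qquad|P|\le\frac3\ell,\qquad\Big|\frac{P'}P\Big|\le\frac{3|\theta|}{\ell^2}\le\frac r{2\ell}.$$
For $|m|>rs$ it follows that $\sgn(m)\Re\phi_m'\ge|m|/(2\ell)$ in this disc. Since $\phi_m$ is real on the real axis,
$$\big|e^{-i\phi_m(\theta-i\sgn(m)t)}\big|\le e^{-|m|t/(2\ell)}\qquad\text{for }\theta\in[-2\delta,2\delta],\quad0\le t\le\frac1{2s}.$$
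These points lie in the disc because $s\delta\ge12$.

We replace the segment $[-2\delta,2\delta]$ in the integral by the other three sides of this rectangle. On the vertical sides, and on the rest of $[-\pi,\pi]$, the integrand is at most $s^Ce^{-q}$, by \eqref{fsmall} and $\ell\ge1/s$. On the horizontal side it is at most $s^Ce^{-r/(4\ell)}$, and $r/(4\ell)\ge s^{3/4}/(4\log s)\ge K\ge q$. Therefore
\begin{equation}\label{high}
|f_m|\le s^Ce^{-q}\qquad(|m|>rs).
\end{equation}

\emph{Step 3: summation.} The derivatives of order at most $8$ of $f$ are bounded by $s^C$, by Cauchy's estimates in the strip. Since $1-|\gamma^{\pm1}0|=\ell\ge1/s$, the same holds for the map $\gamma$ on the circle and for $P(\gamma^{-1}0,\cdot)^\sigma$, and hence for $\pi(\gamma^{-1})f$. So $|f_m|\le s^C|m|^{-8}$. Taking the geometric mean with \eqref{high} gives $|f_m|\le s^Ce^{-q/2}|m|^{-4}$ for $|m|>rs$. By \eqref{growth},
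$$\sum_{|m|>rs}|c_mf_m|\le s^Ce^{-q/2}.$$
Together with \eqref{step1}, \eqref{low} and $q\le K$, this proves the lemma.
\end{proof}

\subsection{Widening the gap}

\begin{prop}\label{widen}
There is $C_1\ge2$ with the following property. Let $0<r\le1$, $R\ge r$ and $K\le s^{1/4}$, and suppose that
$$K':=K\exp(-C_1Rr^{-3})\ge C_1\log s .$$
Then $\mathrm{Gap}(r,K)$ implies $\mathrm{Gap}(R,K')$.
\end{prop}

\begin{proof}
The hypotheses force $r^{-2}\le\log s$, so Lemma \ref{arcs} is available.

Since $\Gamma0$ is $D_0$-dense, there is $C_3\ge1$ with the following property: for every $\theta$ and every small $t>0$, some point $(1-\ell)e^{i\theta'}\in\Gamma0$ satisfies $t/C_3\le\ell\le C_3t$ and $|\theta'-\theta|\le C_3t$. For a constant $B\ge1$ to be chosen, put
$$M=\lceil BRr^{-3}\rceil,\qquad\eta=\frac{4^{-M}K}{C_3s},\qquad t_j=4^j\eta\quad(1\le j\le M).$$
We have $Rr^{-3}\ge r^{-2}\ge1$ and $r\ge e^{-1/r^2}$. So if $C_1$ is large in terms of $B$ and $C_3$, then
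\begin{equation}\label{eta}
rs\eta\ge2K',\qquad\text{and hence}\qquad s\eta\ge C_3 .
\end{equation}

Fix $\theta_0$. For each $j$ choose $(1-\ell_j)e^{i\theta_j}\in\Gamma0$ with
$$t_j/C_3\le\ell_j\le C_3t_j,\qquad|\theta_j-\theta_0-4C_3t_j|\le C_3t_j .$$
Then $1/s\le\ell_j\le K/s$. The arc $I_j=\{|\theta-\theta_j|\le r\ell_j/100\}$ lies in $\theta_0+[2C_3t_j,6C_3t_j]$, so these arcs are disjoint. By Lemma \ref{arcs},
$$\log|F(e^{-i\theta})|\le C\log s-cr^2st_j\qquad(\theta\in I_j),$$
while $\log|F|\le C\log s$ on the whole circle.

Seen from $(1-\eta)e^{-i\theta_0}$, the harmonic measure of $\{e^{-i\theta}:\theta\in I_j\}$ is at least
$$\frac1{2\pi}\int_{I_j}\frac{\eta\,d\theta}{\eta^2+(\theta-\theta_0)^2}\ge\frac{cr\eta}{t_j}.$$
Each arc thus contributes the same amount, and subharmonicity gives
$$\log|F((1-\eta)e^{-i\theta_0})|\le C\log s-cMr^3s\eta .$$
The constants $C,c$ here do not depend on $\theta_0$, $B$ or $C_1$. Fix $B$ with $cB\ge4$. Then $|F|\le s^Ce^{-4Rs\eta}$ on the circle $|w|=1-\eta$.

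For $0\le m\le Rs$ we have $e^{m/s}(1-\eta)^{-m}\le e^{3m\eta}\le e^{3Rs\eta}$. By Cauchy's inequality and \eqref{eta},
$$|c_m|\le s^Ce^{-Rs\eta}\le s^Ce^{-2K'}\le e^{-K'},$$
provided $C_1\ge C$.

For $m<0$, apply the same argument to the distribution $f\mapsto\cL(f(\bar\zeta))$. Its coefficients are $c_{-m}$, and it is invariant under the complex conjugate of $\Gamma$, whose orbit is again $D_0$-dense. Invariance, density and \eqref{growth} are all that we have used.
\end{proof}

\subsection{Proof of \eqref{mass}; every ball carries mass}
We first show that a wide enough gap is impossible. Let $d(0,z)\le D_0$. The function $P(z,e^{i\theta})^\sigma$ has $L^2$ norm $1$, and it is holomorphic and bounded by $e^{Cs}$ in a fixed strip $|\Im\theta|\le c$. So its Fourier coefficients have modulus at most $1$, and there is $R_0=R_0(X)\ge1$ such that they are at most $e^{-c|m|/2}$ for $|m|>R_0s$. If $\mathrm{Gap}(R_0,2\log s)$ held, then \eqref{inv} and \eqref{growth} would give
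$$\sup_X|\psi_\lambda|\le(2R_0s+1)s^{-2}+C\sum_{|m|>R_0s}(s+|m|)^2e^{-c|m|/2}.$$
For large $s$ this contradicts $\|\psi_\lambda\|_{L^2}=1$.

Now let $0<r\le1$, put
$$C_2=C_1(3+8R_0),\qquad K=C_1e^{C_2/r^2}\log s,$$
and suppose that $K\le s^{1/4}$. We claim that $\mathrm{Gap}(r,K)$ fails.

Suppose it holds, and choose $k_0\geq 0$ with $2^{k_0}r\in(\frac12,1]$. Apply Proposition \ref{widen} to pass from $2^kr$ to $2^{k+1}r$ for $0\le k<k_0$, and once more to pass from $2^{k_0}r$ to $R_0$. Altogether these steps multiply $K$ by at least
$$\exp\Big(-2C_1\sum_{k\ge0}4^{-k}r^{-2}-8C_1R_0\Big)\ge e^{-C_2/r^2}.$$
So the second parameter stays in $[C_1\log s,s^{1/4}]$, and every step is legitimate. We arrive at $\mathrm{Gap}(R_0,C_1\log s)$, which we have just excluded. This proves the claim.

Finally, take $C_0\ge16C_2$ and let $r$ be as in \eqref{mass}, so that $e^{C_0/r^2}\le\lambda^{1/10}$. For large $\lambda$ we have $C_1e^{16C_2/r^2}\log s\le s^{1/4}$, and the claim applies with $r/4$ in place of $r$. Hence some $m$ with $|m|\le rs/4$ satisfies $|c_m|>s^{-C_1\exp(16C_2/r^2)}$. By Lemma \ref{radial},
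$$\sup_{B_r(x)}|\psi_\lambda|\ge c\,s^{-\frac12-C_1\exp(16C_2/r^2)}\ge\lambda^{-\exp(C_0/r^2)}$$
if $C_0$ is large enough. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of the lower bound in variable curvature}

In this section the sectional curvatures of $X$ are at most $-b^2<0$, and $D_0=\operatorname{diam}X$.

\subsection{Geodesics that miss a small ball}

\begin{lem}\label{escape}
Let $x,y\in X$, $0<r\le\frac12$ and $T>0$. Let $\mu$ be the uniform probability measure on the unit sphere $S_yX$. Let $\mathcal E$ be the set of $\theta\in S_yX$ whose geodesic avoids $B_r(x)$ during $[0,T]$. Then
$$\mu(\mathcal E)\le C\exp\Big(-\frac{c\,r^{n-1}T}{\log(1/r)}\Big).$$
\end{lem}

\begin{proof}
We work in the universal cover. Let $\gamma_\theta$ be the ray with direction $\theta$ from a fixed lift of $y$, and let $J(t,\theta)\,dt\,d\mu(\theta)$ be the volume element in polar coordinates. Put
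$$d_t(\theta,\theta')=d(\gamma_\theta(t),\gamma_{\theta'}(t)),\qquad V_t(\theta,\rho)=\{\theta':d_t(\theta,\theta')<\rho\}.$$
We use two standard facts, valid for every $D>0$.
\begin{enumerate}
\item[(a)] The distance $d_t$ increases with $t$. If $d_t(\theta,\theta')\le D$, then $d_u(\theta,\theta')\le C_De^{-b(t-u)}$ for $0\le u\le t$.
\item[(b)] If $t,t'\ge1$ and $d(\gamma_\theta(t),\gamma_{\theta'}(t'))\le D$, then $J(t,\theta)\le C_DJ(t',\theta')$.
\end{enumerate}
Fact (a) is triangle comparison, and (b) is bounded distortion. Indeed, $\partial_t\log J$ is the mean curvature of the sphere of radius $t$. For $t\ge1$ it is bounded, and it differs by $O(e^{-bt})$ from the mean curvature of the tangent horosphere. The latter is H\"older continuous on $SX$, because the unstable bundle is (see \cite[\S19.1]{KH}). Integrating in $t$ and using (a) gives (b).

Fix $D=2D_0+1$. Given $\theta$ and $t\ge D_0+2$, choose a lift $z$ of $x$ within distance $D_0$ of $\gamma_\theta(t)$. Let $\Sigma_t(\theta)$ be the set of directions whose ray meets $B_{r/2}(z)$. Such a ray is in this ball only at times $u$ with $|u-t|<D_0+\frac12$, so $\Sigma_t(\theta)\subset V_t(\theta,D)$. It spends time at most $r$ there. So by (b),
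$$cr^n\le\operatorname{Vol}B_{r/2}(z)\le CrJ(t,\theta)\,\mu(\Sigma_t(\theta)).$$
Integrating the volume element over $[t,t+1]\times V_t(\theta,3D)$ gives
$$J(t,\theta)\,\mu(V_t(\theta,3D))\le C\operatorname{Vol}B_{3D+1}(\gamma_\theta(t))\le C.$$
Therefore
\begin{equation}\label{shadow}
\mu(\Sigma_t(\theta))\ge cr^{n-1}\mu(V_t(\theta,3D)).
\end{equation}

Choose $L=C\log(1/r)$ so that $L\ge D_0+2$ and $C_De^{-b(L-D_0-1)}<r/2$. For $k\ge1$ put
$$\mathcal E_k=\bigcup_{\theta\in\mathcal E}V_{kL}(\theta,D).$$
By (a), $\mathcal E\subset\mathcal E_{k+1}\subset\mathcal E_k$. Suppose $(k+1)L\le T$, and let $\{\theta_i\}$ be a maximal $2D$-separated subset of $\mathcal E$ for $d_{kL}$. The sets $\Sigma_{kL}(\theta_i)$ are disjoint subsets of $\mathcal E_k$, and the sets $V_{kL}(\theta_i,3D)$ cover $\mathcal E_k$.

Moreover, $\Sigma_{kL}(\theta_i)$ does not meet $\mathcal E_{k+1}$. A ray in both sets would be within $r/2$ of a lift of $x$ at some time $u\le kL+D_0+1$. By (a) and the choice of $L$, it would at that time be within $r/2$ of a ray from $\mathcal E$. This contradicts the definition of $\mathcal E$.

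Summing \eqref{shadow} over $i$ now gives $\mu(\mathcal E_{k+1})\le(1-cr^{n-1})\mu(\mathcal E_k)$. The lemma follows by iteration.
\end{proof}

\subsection{Proof of \eqref{exc} and \eqref{NCmass}; counting exceptional eigenfunctions}
Let $h$ be a small power of $\frac12$, and let $\mathcal J_h=\{j:1\le h^2\lambda_j<4\}$. We use real symbols supported in $\{\frac12\le|\xi|\le3\}$. Fix such a symbol $\chi=\chi(|\xi|)$, with $0\le\chi\le1$ and $\chi=1$ near $[1,2]$. Let $G^t$ be the Hamiltonian flow of $|\xi|^2/2$, let $Y$ be its generator, and put
$$W_j(a)=\Re\langle\Op(a)\psi_{\lambda_j},\psi_{\lambda_j}\rangle .$$
The semiclassical calculus \cite[Ch.~4 and 14]{Zw} gives the following for $j\in\mathcal J_h$, where $\|\cdot\|$ is a $C^k$ norm with $k=k(n)$:
\begin{align}
|W_j(Ya)|&\le Ch\|a\|,\label{Q1}\\
W_j(a)&\ge-Ch\|a\|\qquad\text{if }a\ge0,\label{Q2}\\
\Big|W_j(f\chi)-\int_Xf|\psi_{\lambda_j}|^2\Big|&\le Ch\|f\|\qquad\text{for }f\in C^\infty(X),\label{Q3}\\
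\sum_{j\in\mathcal J_h}W_j(a)^2&\le Ch^{-n}\Big(\int_{T^*X}a^2+h\|a\|^2\Big).\label{Q4}
\end{align}
These come, respectively, from the commutator formula, the sharp G\aa rding inequality, the functional calculus, and the Hilbert--Schmidt norm of $\Op(a)$.

For a constant $B\ge1$ to be chosen, put
$$r=B\Big(\frac{(\log\log h^{-2})^2}{\log h^{-2}}\Big)^{\frac1{n-1}},\qquad T=\kappa\log(1/h).$$
Fix $x$. Take $0\le f\le1$ equal to $1$ on $B_{2r}(x)$, supported in $B_{3r}(x)$, with $\|f\|\le Cr^{-k}$. Fix a smooth $0\le\beta\le1$ with $\beta=1$ on $(-\infty,\frac12]$ and $\beta=0$ on $[1,\infty)$. Regarding $f$ as a function on $T^*X$, define
$$u=\frac3r\int_0^Tf\circ G^t\,dt,\qquad a=\chi\,\beta(u).$$
Derivatives of $G^t$ of order at most $k$ grow at most like $e^{Ct}$ on the support of $\chi$, and $r^{-1}\le\log h^{-2}$. So we can fix $\kappa=\kappa(X,g)>0$ such that $a$, $\chi u$ and $(f\chi)\circ G^t$, for $0\le t\le T$, all have norm at most $h^{-1/4}$ when $h$ is small.

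Since $\chi$ is invariant under the flow, \eqref{Q1} and \eqref{Q3} give
$$W_j(\chi u)=\frac{3T}r\int_Xf|\psi_{\lambda_j}|^2+O(h^{1/2}).$$
Pointwise we have $\chi\le a+2\chi u$. Hence, by \eqref{Q2} and \eqref{Q3},
$$1\le W_j(a)+\frac{6T}r\int_{B_{3r}(x)}|\psi_{\lambda_j}|^2+O(h^{1/2}).$$
Call $j\in\mathcal J_h$ \emph{bad at $x$} if $\int_{B_{3r}(x)}|\psi_{\lambda_j}|^2\le r/(24T)$. For such $j$ we get $W_j(a)\ge\frac12$.

Suppose the unit speed geodesic of a covector in $\operatorname{supp}\chi$ meets $B_r(x)$ during $[0,T/4]$. The speed of its $G^t$ trajectory lies in $[\frac12,3]$, so this trajectory spends time at least $r/3$ in $B_{2r}(x)$ before time $T$. Then $u\ge1$ and $a=0$. Lemma \ref{escape}, integrated over $y$ and $|\xi|$, therefore gives
$$\int_{T^*X}a^2\le C\exp\Big(-\frac{cr^{n-1}T}{\log(1/r)}\Big)\le C(\log h^{-2})^{-cB}.$$
By \eqref{Q4}, at most $Ch^{-n}\big((\log h^{-2})^{-cB}+h^{1/2}\big)$ indices are bad at $x$.

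Now let $x$ run over a maximal $r$-separated subset of $X$. It has at most $Cr^{-n}\le C(\log h^{-2})^2$ points. Choose $B$ with $cB\ge A+2$. Then at most $Ch^{-n}(\log h^{-2})^{-A}$ indices in $\mathcal J_h$ are bad at some point of this set. We remove these indices for every small dyadic $h$, together with the boundedly many indices below this range. What remains is $S$, and summing over $h$ gives \eqref{exc}.

Let $j\in S\cap\mathcal J_h$. Every ball of radius $4r$ contains a ball of radius $3r$ centered at a point of the separated set. Hence, for all $x\in X$,
$$\int_{B_{4r}(x)}|\psi_{\lambda_j}|^2\ge\frac r{24T}\ge(\log\lambda_j)^{-3}.$$
Since $4r\le r_j$ when the constant in $r_j$ is large enough, this is \eqref{NCmass}. The proof of Theorem \ref{NC} is complete. \qed

\end{document}
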